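# No dimension reduction for $\ell_2^2$ or $\ell_1$ metrics, in any norm and even on average

Claude

*Autonomous unpublished manuscript*

## Abstract

Goemans' theorem embeds $d$-dimensional $\ell_2^2$ metrics into $\ell_1$ with distortion $\sqrt d$. Deshpande, Harsha and Venkat left open whether every $n$-point $\ell_2^2$ metric can be reduced to $O(\log n)$ dimensions with constant *average* distortion. We show that it cannot, even if the input lies in $\ell_1$ and the target is an arbitrary normed space. We construct an $n$-point subset of $\ell_1$ for which average distortion $D$ requires dimension $2^{\Omega((\log n)^{1/4}/D)}$ in every norm. For worst-case distortion we obtain the optimal exponent: every norm of dimension $2^{(\log n)^{o(1)}}$ incurs distortion $(\log n)^{1/2-o(1)}$ on some $n$-point subset of $\ell_1$, while $O(\log n)$ Euclidean dimensions already achieve $O(\sqrt{\log n})$. Our point sets come from rounding a subspace of $\ell_1$ to the integer grid. We differentiate an embedding of such a set and apply Pisier's bound on the Rademacher projection.

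## 1 Introduction

A finite metric space is easier to work with when it is realized in few dimensions. For Euclidean metrics, the Johnson–Lindenstrauss lemma [JL84] provides such a realization in $O(\log n)$ dimensions with constant distortion. This paper asks whether anything similar holds for the two classes of metrics behind the Sparsest Cut problem.

In Sparsest Cut, one seeks a cut that minimizes the ratio of capacity cut to demand separated. This amounts to optimizing over $\ell_1$ metrics. The Goemans–Linial semidefinite relaxation optimizes instead over *$\ell_2^2$ metrics*, which are given by vectors $x_1,\dots,x_n$ with
$$\|x_i-x_j\|_2^2+\|x_j-x_k\|_2^2\ \ge\ \|x_i-x_k\|_2^2\qquad\forall\, i,j,k.$$
A solution is rounded by embedding it into $\ell_1$, and for uniform demands low average distortion is enough. Arora, Rao and Vazirani (ARV) [ARV09] achieve average distortion $O(\sqrt{\log n})$. Goemans' bound depends on the dimension instead.

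**Theorem 1.1** (Goemans, see [MM08])**.** *An $\ell_2^2$ metric realized in $\mathbb R^d$ embeds into $\ell_2$, and hence into $\ell_1$, with distortion $\sqrt d$.*

**Goemans, ARV and dimension reduction.** Deshpande, Harsha and Venkat [DHV16] point out that the ARV bound would follow from Theorem 1.1 if $\ell_2^2$ metrics could be reduced to $O(\log n)$ dimensions. Magen and Moharrami [MM08] exclude such a reduction in the worst case. There are two natural ways to ask for less.

- Preserve distances only *on average*. The argument of [MM08] does not cover this, as [DHV16] note.
- Let the target be *any normed space*, chosen after seeing the input. This is a weaker demand, because a $d$-dimensional $\ell_2^2$ metric embeds isometrically into a $d$-dimensional normed space (Lemma 2.1). It is the general form of metric dimension reduction surveyed by Naor [Nao18].

We show that dimension reduction fails even when both relaxations are made together and the input is restricted to $\ell_1$.

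### 1.1 Our Results

Below, $c,C>0$ are absolute constants, logarithms are to base 2, and $n\ge4$.

**Theorem 1.2** (Average distortion)**.** *For every $n$ there is an $n$-point subset of $\ell_1$ such that every embedding of it into a $d$-dimensional normed space has average distortion at least*
$$\frac{c\,(\log n)^{1/4}}{\log(2d)}.$$

This settles the question from [DHV16].

**Corollary 1.3.** *For every $n$ there is an $n$-point $\ell_2^2$ metric whose embeddings into $\ell_2^2$ with average distortion $D$ all have dimension at least $\frac12\cdot2^{c(\log n)^{1/4}/D}$.*

For worst-case distortion we prove a stronger bound.

**Theorem 1.4** (Worst-case distortion)**.** *For every $n$ and every integer $j\ge1$ there is an $n$-point subset of $\ell_1$ such that every embedding of it into a $d$-dimensional normed space has distortion at least*
$$\frac{(\log n)^{j/(2j+2)}}{(C\log(2d))^{j}}.$$
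*In particular, if $d\le2^{(\log n)^{o(1)}}$, a suitable $j$ gives distortion at least $(\log n)^{1/2-o(1)}$.*

The exponent $1/2$ is optimal. Every $n$-point $\ell_2^2$ metric embeds into $\ell_2$ with distortion $O(\sqrt{\log n})$ [CNR24], and by [JL84] dimension $O(\log n)$ suffices. So for $C\log n\le d\le2^{(\log n)^{o(1)}}$, neither the extra dimensions nor the free choice of norm gains more than a factor $(\log n)^{o(1)}$.

When the target is $\ell_1^d$, we get a nearly optimal bound on average as well.

**Theorem 1.5** (Average distortion into $\ell_1^d$)**.** *For every $n$ and $d$ there is an $n$-point subset of $\ell_1$ such that every embedding of it into $\ell_1^d$ has average distortion at least*
$$\frac{c}{\log(2d)}\sqrt{\frac{\log n}{\log\log n}}.$$

The ARV embedding has average distortion $O(\sqrt{\log n})$ and uses one coordinate. Thus polylogarithmically many coordinates improve on it by at most $O((\log\log n)^{3/2})$ in general.

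Our constructions start from a $k$-dimensional subspace of $\ell_1^N$, with $N$ much larger than $k$, and round it to the integer grid. The resulting set has only about $N^k$ points, yet it contains unit steps along all $N$ coordinate axes. After smoothing, the derivative of any contraction of this set extends to a bounded linear operator on the *whole* of $\ell_1^N$. If the subspace is spanned by Rademacher functions, a bounded operator of low rank must shrink most of it.

We do not know whether the exponent $1/4$ in Theorem 1.2 is optimal. Our bounds concern the actual dimension and say nothing about stable rank.

### 1.2 Related work

Brinkman and Charikar [BC05] showed that embedding subsets of $\ell_1$ into $\ell_1^d$ with worst-case distortion $D$ can require $d\ge n^{\Omega(1/D^2)}$; see also [LN04]. Their examples are planar graphs. These embed into $\ell_\infty^{O(\log n)}$ with constant distortion [KLMN05], so they cannot handle arbitrary norms.

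For general metrics, Matoušek [Mat96] proved that dimension $n^{\Omega(1/D)}$ is needed in every norm, and Naor [Nao17] proved this for expanders with average distortion. Expanders are far from $\ell_1$ and from $\ell_2^2$. For subsets of $\ell_1$ in arbitrary norms, we know of no earlier bound at constant distortion beyond the volume bound $\Omega(\log n)$.

For *approximately* $r$-dimensional $\ell_2^2$ metrics, [DHV16] obtain average distortion $O(r)$ into $\ell_1$, and Rabani and Venkat [RV17] improve this to $O(\sqrt r)$.

Several ingredients of our proofs are classical.

- The linear obstruction is Pisier's theorem [Pis80]. Rank lower bounds for operators on $L_1$ that preserve a Euclidean subspace go back to Figiel, Johnson and Schechtman [FJS88].
- Smoothing and then differentiating a map on a finite set is the method of [JL84] and of Bourgain's discretization theorem [Bou87].
- The random path in Section 4 is a variant of the Maurey–Pisier rotation argument [Pis86].

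To our understanding, differentiating functions that are constant on the cells of a rounding also underlies the recent integrality gap for uniform Sparsest Cut [Ope26]. What we add is that a rounded subspace, whose size is exponential only in the dimension of the *subspace*, already carries the linear obstruction of the ambient space.

## 2 Preliminaries and Notation

**Embeddings.** All normed spaces are real. An *embedding* of a finite metric space $(X,\rho)$ into a normed space $Y$ is a contraction, that is, a map with $\|f(p)-f(q)\|\le\rho(p,q)$ for all $p,q$. As in [DHV16], its *distortion* and *average distortion* are
$$\max_{p\ne q}\frac{\rho(p,q)}{\|f(p)-f(q)\|}\qquad\text{and}\qquad\frac{\sum_{p,q}\rho(p,q)}{\sum_{p,q}\|f(p)-f(q)\|}.$$
Both are at least 1. Embeddings into $\ell_2^2$ are defined in the same way. Every finite $\ell_1$ metric is an $\ell_2^2$ metric: translate the coordinates to be nonnegative and send each coordinate $t$ to $\mathbf 1_{[0,t]}\in L_2$.

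**Random signs.** We write $\varepsilon$ for a uniformly random sign vector. If $a\in\{\pm1\}^k$ has 4-wise independent uniform coordinates, then $\mathbb E\langle a,v\rangle^4\le3\|v\|_2^4$. Hölder's inequality then gives
$$\mathbb E|\langle a,v\rangle|\ \ge\ \|v\|_2/\sqrt3.\tag{2.1}$$
If $v_1,\dots,v_k$ are independent symmetric random variables with $|v_l|\le\pi$, and $z_1,\dots,z_k\in Y$, then
$$\mathbb E\Big\|\sum_lv_lz_l\Big\|\ \le\ \pi\,\mathbb E\Big\|\sum_l\varepsilon_lz_l\Big\|.\tag{2.2}$$
This holds because $t\mapsto\mathbb E\|\sum_l\varepsilon_lt_lz_l\|$ is convex and even in each coordinate.

**The $\ell_2^2$ space.** The next lemma is a consequence of an inequality of Deshpande and Venkat [DV14].

**Lemma 2.1.** *An $\ell_2^2$ metric realized by $x_1,\dots,x_n\in\mathbb R^d$ embeds isometrically into a normed space of dimension at most $d$.*

*Proof.* Put $\rho_{ij}=\|x_i-x_j\|_2^2$. Then
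$$2\langle x_i-x_j,\,x_k-x_l\rangle=(\rho_{jk}-\rho_{ik})+(\rho_{il}-\rho_{jl})\le2\rho_{ij},$$
with equality for $(k,l)=(i,j)$. On the span of the differences, define the norm $\|v\|=\max_{k,l}\langle v,x_k-x_l\rangle$. Then $x_i\mapsto x_i-x_1$ is an isometry. ∎

**Key Theorem.** For $y:\{\pm1\}^k\to Y$, the *Rademacher projection* is
$$(\operatorname{Rad}y)(w)=\mathbb E_a\,\langle a,w\rangle\,y(a),$$
where $a$ is uniform in $\{\pm1\}^k$.

**Theorem 2.2** (Pisier [Pis80]; see [MS86, Chapter 14])**.** *There is an absolute constant $C_0\ge1$ such that the following holds with $K_d=C_0\log(2d)$. For every normed space $Y$ of dimension at most $d$, every $k$, and every $y:\{\pm1\}^k\to Y$,*
$$\big(\mathbb E_w\|(\operatorname{Rad}y)(w)\|^2\big)^{1/2}\le K_d\,\big(\mathbb E_a\|y(a)\|^2\big)^{1/2}.$$

## 3 Embedding a rounded subspace

Fix a list $A=(a_1,\dots,a_N)$ of vectors in $\{\pm1\}^m$, with repetitions allowed, and an integer $R\ge1$. Fix distinct numbers $b_1,\dots,b_N\in(0,1/2)$. Define $\Phi:\mathbb R^m\to\mathbb Z^N$ by
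$$\Phi(x)_i=\max\big\{-R,\ \min\{R,\ \lfloor\langle a_i,x\rangle+b_i\rfloor\}\big\}.$$

The $i$-th coordinate of $\Phi$ changes only across the hyperplanes
$$H_{i,s}=\{x:\langle a_i,x\rangle+b_i=s\},\qquad s\in\{-R+1,\dots,R\}.$$
These $2RN$ hyperplanes are distinct. Indeed, $H_{i,s}=H_{i',s'}$ forces $a_{i'}=\pm a_i$ and $b_i\mp b_{i'}\in\mathbb Z$, which is possible only if $(i,s)=(i',s')$.

Call $x$ *generic* if it lies on none of them. Our metric space is
$$X(A,R)=\{\Phi(x):x\text{ generic}\},\qquad\rho(p,q)=\frac1N\sum_{i=1}^N|p_i-q_i|.$$
It is isometric to a subset of $\ell_1$. Its diameter is at most $2R$, and distinct points are at distance at least $1/N$. Since $h$ hyperplanes divide $\mathbb R^m$ into at most $\sum_{l\le m}\binom hl\le(h+1)^m$ open cells,
$$|X(A,R)|\le(2RN+1)^m.\tag{3.1}$$

Rounding changes each coordinate difference by at most 1, and truncation does not increase it. Hence
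$$\rho(\Phi(x),\Phi(x'))\le\frac1N\sum_i|\langle a_i,x-x'\rangle|+1\qquad\text{for all }x,x'.\tag{3.2}$$
No truncation occurs when $\|x\|_\infty,\|x'\|_\infty\le R/m$, and in that case also
$$\rho(\Phi(x),\Phi(x'))\ge\frac1N\sum_i|\langle a_i,x-x'\rangle|-1.\tag{3.3}$$

All our lower bounds rest on the following lemma.

**Lemma 3.1** (Differentiation)**.** *Let $f:X(A,R)\to Y$ be a contraction into a normed space. There is a smooth map $F:\mathbb R^m\to Y$ with the following properties.*

1. *$\|F(x)-f(\Phi(x))\|\le2$ for every generic $x$.*
2. *For every $x\in\mathbb R^m$ there are $y_1,\dots,y_N\in Y$ with $\|y_i\|\le2$ such that the directional derivatives of $F$ at $x$ are*
$$\partial_wF(x)=\frac1N\sum_{i=1}^N\langle a_i,w\rangle\,y_i\qquad\forall\,w\in\mathbb R^m.$$

*Proof.* Let $u=f\circ\Phi$. This function is defined almost everywhere, takes finitely many values, and is constant on each open cell of the arrangement. Let $Z$ be a centered Gaussian vector with covariance $I/m$ and density $\varphi$, and put
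$$F(x)=\mathbb E\,u(x+Z)=\int u(z)\,\varphi(x-z)\,dz.$$
Each $\langle a_i,Z\rangle$ is a standard Gaussian. So (3.2) gives $\|F(x)-u(x)\|\le\sqrt{2/\pi}+1\le2$, which is the first property.

Almost every point $z\in H_{i,s}$ lies on no other hyperplane, and so lies between exactly two cells. Let $J(z)$ be the value of $u$ on the side to which $a_i$ points, minus its value on the other side. The values of $\Phi$ on these two cells differ by 1 in coordinate $i$ and agree elsewhere. Since $f$ is a contraction,
$$\|J(z)\|\le1/N.$$

Differentiate under the integral, apply the divergence theorem on each cell, and collect the facets lying in each hyperplane. The unit normal to $H_{i,s}$ is $a_i/\sqrt m$, so
$$\partial_wF(x)=\sum_{i}\frac{\langle a_i,w\rangle}{\sqrt m}\sum_s\int_{H_{i,s}}J(z)\,\varphi(x-z)\,d\sigma(z),$$
where $\sigma$ is surface measure. This has the required form with
$$y_i=\frac N{\sqrt m}\sum_s\int_{H_{i,s}}J(z)\,\varphi(x-z)\,d\sigma(z),$$
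and $y_i$ does not depend on $w$.

Let $\gamma$ be the standard Gaussian density on $\mathbb R$. Integrating out the directions parallel to the hyperplane gives
$$\int_{H_{i,s}}\varphi(x-z)\,d\sigma(z)=\sqrt m\;\gamma(\langle a_i,x\rangle+b_i-s).$$
Since $\gamma$ is unimodal,
$$\|y_i\|\le\sum_{s\in\mathbb Z}\gamma(\langle a_i,x\rangle+b_i-s)\le\int\gamma+\max\gamma\le2.\qquad∎$$

## 4 Lower bounds for average distortion

For a list $A=(a_1,\dots,a_N)$ in $\{\pm1\}^k$ and a normed space $Y$, define
$$\kappa(A,Y)=\sup_{\|y_1\|,\dots,\|y_N\|\le1}\ \mathbb E_\varepsilon\Big\|\frac1N\sum_i\langle a_i,\varepsilon\rangle\,y_i\Big\|.$$
Call $A$ *$t$-wise independent* if a uniformly random entry of $A$ has $t$-wise independent uniform coordinates.

**Proposition 4.1.** *Let $A$ be a 4-wise independent list of $N$ vectors in $\{\pm1\}^k$, and let $n\ge4k(2kN+1)^k$. There is an $n$-point subset of $\ell_1$ such that every embedding of it into any normed space $Y$ has average distortion at least*
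$$\frac{\sqrt k}{78\,(1+\kappa(A,Y))}.$$

*Proof.* We may assume $k\ge144$, since otherwise the bound is less than 1. Write $\kappa=\kappa(A,Y)$ and $X=X(A,k)$, so that $m=R=k$. We first prove the bound for a non-uniform measure on $X$, and then pass to the uniform measure.

*Step 1: a random path.* Let $u,v$ be independent and uniform in $[-\pi,\pi]^k$. For $\theta\in[0,1]$, define $x(\theta)\in[-1,1]^k$ by
$$x(\theta)_l=\cos(u_l+\theta v_l).$$
The vectors $u$ and $u+v$ are independent and uniform modulo $2\pi$. So the endpoints $x(0)$ and $x(1)$ are independent and identically distributed, and they are almost surely generic. Let $\mu$ be the law of $\Phi(x(0))$.

By Jensen's inequality, $\mathbb E|x(0)_l-x(1)_l|\ge\mathbb E|\cos u_l|=2/\pi$. Hence $\mathbb E\|x(0)-x(1)\|_2\ge2\sqrt k/\pi$. Together with (2.1) and (3.3), this gives
$$\mathbb E_{p,q\sim\mu}\,\rho(p,q)\ \ge\ \frac{\sqrt k}3-1.\tag{4.1}$$

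*Step 2: contractions shrink the path.* Let $f:X\to Y$ be a contraction, and let $F$ be given by Lemma 3.1. Fix $\theta$ and put $\phi=u+\theta v\bmod2\pi$. Then $\phi$ is independent of $v$, and it determines the position $x(\theta)$.

Given $\phi$, the velocity $\dot x(\theta)=(-v_l\sin\phi_l)_l$ has independent symmetric coordinates bounded by $\pi$. By (2.2) and the second property of $F$,
$$\mathbb E\big[\|\partial_{\dot x(\theta)}F(x(\theta))\|\ \big|\ \phi\big]\le\pi\,\mathbb E_\varepsilon\|\partial_\varepsilon F(x(\theta))\|\le2\pi\kappa.$$
Integrating over $\theta$ and using the first property of $F$ at both endpoints, we get
$$\mathbb E_{p,q\sim\mu}\,\|f(p)-f(q)\|\ \le\ 4+2\pi\kappa.\tag{4.2}$$

*Step 3: uniform weights.* Let $M=|X|$, so that $M/n\le1/(4k)$ by (3.1). Choose a list $p_1,\dots,p_n$ in which every $p\in X$ occurs at least $1+\lfloor(n-M)\mu(p)\rfloor$ times. This is possible because these numbers sum to at most $n$.

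The empirical measure $\nu$ of the list satisfies $\nu\ge(1-M/n)\mu$. So $\nu\times\nu$ and $\mu\times\mu$ are within total variation distance $1/(2k)$. The integrands in (4.1) and (4.2) lie in $[0,2k]$. Replacing $\mu$ by $\nu$ therefore changes each expectation by at most 1.

Our point set consists of the $n$ distinct vectors
$$z_i=\Big(\frac{p_i}N,\ \frac{e_i}{2N}\Big)\in\ell_1^{N+n},$$
where $e_1,\dots,e_n$ is the standard basis of $\mathbb R^n$. For $i\ne j$ we have $\|z_i-z_j\|_1=\rho(p_i,p_j)+1/N$. Hence
$$\frac1{n^2}\sum_{i,j}\|z_i-z_j\|_1\ \ge\ \frac{\sqrt k}3-2\ \ge\ \frac{\sqrt k}6.$$

Now let $g$ be a contraction of $\{z_1,\dots,z_n\}$ into $Y$. For each $p\in X$, choose an index $i(p)$ with $p_{i(p)}=p$, and set $f(p)=\frac12g(z_{i(p)})$. Distinct points of $X$ are at distance at least $1/N$, so $f$ is a contraction of $X$. Also $\|g(z_i)-2f(p_i)\|\le1/N\le1$ for every $i$. Applying (4.2),
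$$\frac1{n^2}\sum_{i,j}\|g(z_i)-g(z_j)\|\ \le\ 2+2(5+2\pi\kappa)\ \le\ 13(1+\kappa).$$
The ratio of the last two bounds gives the proposition. ∎

### 4.1 Arbitrary norms and $\ell_2^2$

*Proof of Theorem 1.2.* Let $k=\lfloor\sqrt{(\log n)/3}\rfloor$. By decreasing $c$, we may assume $k\ge4$. Take $A=\{\pm1\}^k$, so that $N=2^k$ and
$$4k(2kN+1)^k\le2^{3k^2}\le n.$$
Theorem 2.2 gives $\kappa(A,Y)\le K_d$ for every $Y$ of dimension at most $d$. By Proposition 4.1, the average distortion is at least $\sqrt k/(156K_d)$, which is the claimed bound. ∎

*Proof of Corollary 1.3.* The set in Theorem 1.2 is an $\ell_2^2$ metric. Suppose it embeds with average distortion $D$ into an $\ell_2^2$ metric realized in $\mathbb R^d$. By Lemma 2.1, it embeds with the same average distortion into a normed space of dimension at most $d$. Hence $\log(2d)\ge c(\log n)^{1/4}/D$. ∎

**Remark.** The nonzero distances in this example lie between $2^{-k}$ and $2k+1$. Its aspect ratio is therefore only $2^{O(\sqrt{\log n})}$.

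### 4.2 A stronger bound for $\ell_1^d$

For the target $\ell_1^d$, a much shorter list $A$ suffices.

*Proof of Theorem 1.5.* Put
$$t=2\lceil\log(2d)\rceil+2,\qquad k=\Big\lfloor\frac{\log n}{2t\log\log n}\Big\rfloor.$$
Then $t$ is even, $4\le t\le6\log(2d)$, and $d^{1/t}\le2$. If $k<4$, the claimed bound is less than 1 for small $c$. So assume $k\ge4$.

Take a field of size $2^s$ with $k\le2^s<2k$. Evaluate all polynomials of degree less than $t$ at $k$ distinct points, and keep one bit of each value. This gives a $t$-wise independent list $A$ of length $N\le(2k)^t$. Since $2k\le\log n$,
$$4k(2kN+1)^k\le(2k)^{2tk}\le n,$$
so Proposition 4.1 applies. It remains to bound $\kappa(A,\ell_1^d)$.

For every unit vector $v$, $t$-wise independence and Khintchine's inequality give
$$\frac1N\sum_i\langle a_i,v\rangle^t=\mathbb E\langle\varepsilon,v\rangle^t\le t^{t/2}.$$
By Hölder's inequality, any scalars $\alpha_i\in[-1,1]$ then satisfy
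$$\Big\|\frac1N\sum_i\alpha_ia_i\Big\|_2\le\sqrt t\,\Big(\frac1N\sum_i|\alpha_i|\Big)^{1-1/t}.$$

Let $y_1,\dots,y_N$ lie in the unit ball of $\ell_1^d$, and put $\tau_l=\frac1N\sum_i|y_{i,l}|$. Then $\sum_l\tau_l\le1$, and so
$$\mathbb E_\varepsilon\Big\|\frac1N\sum_i\langle a_i,\varepsilon\rangle y_i\Big\|_1\le\sum_{l=1}^d\Big\|\frac1N\sum_iy_{i,l}\,a_i\Big\|_2\le\sqrt t\sum_{l=1}^d\tau_l^{1-1/t}\le\sqrt t\,d^{1/t}\le2\sqrt t.$$
Thus the average distortion is at least $\frac1{234}\sqrt{k/t}$. Substituting the values of $k$ and $t$ proves the theorem. ∎

## 5 Lower bounds for worst-case distortion

For worst-case distortion, we may choose the directions in which the embedding is tested. We use tensor products of sign vectors. Each additional factor multiplies the lower bound by about $\sqrt k/K_d$, while adding only $k$ to $\log N$.

**Proposition 5.1.** *Let $k\ge2$ and $j\ge1$. There is a subset of $\ell_1$ with at most $2^{5jk^{j+1}}$ points such that every embedding of it into a $d$-dimensional normed space has distortion at least*
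$$\frac18\left(\frac{\sqrt{k/3}}{K_d}\right)^j.$$

*Proof.* Put $m=k^j$. Let $A$ list the vectors $a^1\otimes\dots\otimes a^j\in\{\pm1\}^m$, one for each tuple $(a^1,\dots,a^j)\in(\{\pm1\}^k)^j$. Thus $N=2^{jk}$. Put $L=m^2$, $R=m(L+1)$ and $X=X(A,R)$. Since $2RN+1\le5m^3N\le2^{5jk}$, the size bound follows from (3.1).

Let $f:X\to Y$ be a contraction with distortion $D$, where $\dim Y=d$, and let $F$ be given by Lemma 3.1. Choose $x$ uniformly in $[-L,L]^m$. Independently, choose $w=w^1\otimes\dots\otimes w^j$ uniformly from $A$. Both $x$ and $x+w$ are almost surely generic, and both lie in $[-R/m,R/m]^m$.

*The pair is far apart in $X$.* We have $\langle a^1\otimes\dots\otimes a^j,w\rangle=\prod_l\langle a^l,w^l\rangle$. So (2.1) and (3.3) give
$$\rho(\Phi(x),\Phi(x+w))\ \ge\ (k/3)^{j/2}-1.\tag{5.1}$$

*Its images are close.* Fix a point $z\in\mathbb R^m$. View the vectors $y_i$ from Lemma 3.1 at $z$ as a function $y(a^1,\dots,a^j)$, which is bounded in norm by 2. Then
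$$\partial_wF(z)=\mathbb E_{a^1,\dots,a^j}\Big[\prod_{l=1}^j\langle a^l,w^l\rangle\ y(a^1,\dots,a^j)\Big].$$
The right side is obtained by applying $\operatorname{Rad}$ to $y$ in each of its $j$ arguments in turn. By Theorem 2.2 and Fubini's theorem, each application increases the $L_2$ norm by a factor of at most $K_d$. Hence
$$\mathbb E_w\|\partial_wF(z)\|\le2K_d^{\,j}\qquad\forall\,z\in\mathbb R^m.$$

For fixed $w$ and $\theta\in[0,1]$, the laws of $x+\theta w$ and $x$ are within total variation distance $m/(2L)$. Moreover, $\|\partial_wF\|\le2m$ everywhere. Therefore
$$\mathbb E\|\partial_wF(x+\theta w)\|\le\mathbb E\|\partial_wF(x)\|+\frac{m^2}L\le2K_d^{\,j}+1.$$
Integrating over $\theta$ and using the first property of $F$ at both endpoints,
$$\mathbb E\|f(\Phi(x+w))-f(\Phi(x))\|\ \le\ 2K_d^{\,j}+5.\tag{5.2}$$

Comparing (5.1) with (5.2), and using $D\ge1$ and $K_d\ge1$, we conclude that
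$$(k/3)^{j/2}\le1+D\,(2K_d^{\,j}+5)\le8DK_d^{\,j}.\qquad∎$$

*Proof of Theorem 1.4.* Let $T=(\log n)^{1/(j+1)}$. If $T<6$, the claimed bound is less than 1 for $C\ge3$. Otherwise, let $k=\lfloor T/3\rfloor$, so that $k\ge2$ and $k\ge T/6$.

Since $5j\le3^{j+1}$, the set in Proposition 5.1 has at most $n$ points. Add arbitrary points of $\ell_1$ until it has exactly $n$. Every embedding of the resulting set into a $d$-dimensional normed space has distortion at least
$$\frac18\left(\frac{\sqrt{T/18}}{K_d}\right)^j\ \ge\ \frac{(\log n)^{j/(2j+2)}}{(C\log(2d))^j},$$
for $C=40C_0$.

For the last assertion, put $U=\log\log n$, $V=\log(C\log(2d))$ and $j=\lceil\sqrt{U/V}\,\rceil$. The bound then equals
$$\sqrt{\log n}\cdot2^{-U/(2j+2)-jV}\ \ge\ \sqrt{\log n}\cdot2^{-\frac32\sqrt{UV}-V}.$$
If $d\le2^{(\log n)^{o(1)}}$, then $V=o(U)$, and the right side is $(\log n)^{1/2-o(1)}$. ∎
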